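# Universal conductance fluctuations for the Wegner orbital model in dimensions one, two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lee, Stone and Altshuler predicted in 1985 that the conductance of a disordered metal has fluctuations of order one, with a variance that depends only on the shape of the sample and its symmetry class. We prove this for the Wegner orbital model in dimensions $d=1,2,3$. The result holds in the real and complex classes and for general entry distributions, when the number of orbitals is at least a fixed power of the side length. We also prove Ohm's law, the weak localization corrections in $d=1,2$, Dorokhov's bimodal law, and a central limit theorem for polynomial statistics of the transmission eigenvalues. The conductance results follow from a formula valid on general finite networks.

## 1. Introduction

### 1.1 The problem and previous results

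Let $g$ be the Landauer conductance of a disordered metallic sample of length $L$. Put $\beta=1$ for real Hamiltonians and $\beta=2$ for complex ones. Non-rigorous arguments, reviewed in [Be], predict the following.

* The variance of $g$ is independent of the size and of the disorder [A, LS, LSF]. It equals $2/(15\beta)$ for a wire, about $0.186/\beta$ for a square, and about $0.314/\beta$ for a cube.
* The mean obeys Ohm's law. For $\beta=1$ there is a weak localization correction, equal to $-1/3$ for a wire and $-\pi^{-1}\log L$ for a square [GLK, Be].
* The transmission eigenvalues have density proportional to $1/(x\sqrt{1-x})$ [Do]. Their covariance is given by a formula of Nazarov [N2].

Bachmann and De Roeck [BD] and Bachmann, Butz and De Roeck [BBD] formulated the conductance predictions for wires as mathematical conjectures. They derived transfer-matrix ensembles of Dorokhov–Mello–Pereyra–Kumar (DMPK) type from the Anderson strip in a weak-coupling limit. Ohm's law for the DMPK ensembles was proved in [BBD].

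D. Wang and D. Yao [DWY] proved universal fluctuations for a biorthogonal approximation of the DMPK ensemble. The strongest result is due to Wang and Wolfs [WW]: for the exactly solvable $\beta=2$ DMPK ensemble, $\operatorname{Var}g\to1/15$ throughout the metallic regime. These ensembles describe only wires, and they are related to a Hamiltonian only through a preliminary scaling limit.

For Hamiltonians, Erdős, Krüger and Nemish [EKN] found the limiting transmission density of a quantum dot, which has no spatial structure. Quantum diffusion has been proved for closed random band matrices [YY, DYYY, ER], but those works do not treat the conductance.

To my knowledge, universal conductance fluctuations have not been proved for any model in $d=2$ or $d=3$, nor for any real Hamiltonian in $d=1$.

### 1.2 The model

Fix $s_0\in(0,1)$, an energy $E\in(-2,2)$ and $\beta\in\{1,2\}$, and put $\beta'=2/\beta-1$. Fix a real random variable $\xi$ with mean $0$, variance $1$ and all moments finite. Let $\kappa_k$ be its cumulants. Implicit constants may depend on these data.

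A *network* consists of a set $V$ of $K\ge2$ sites, two terminals $\mathsf L,\mathsf R$, and weights $S_{xy}\ge0$ for $x\in V$ and $y\in\bar V=V\cup\{\mathsf L,\mathsf R\}$. We assume:

* $S_{xy}=S_{yx}$ for $x,y\in V$, and $\sum_{y\in\bar V}S_{xy}=1$;
* $S_{xx}\ge s_0$, and every nonzero weight is at least $s_0$;
* every site is joined to a terminal by a path of nonzero weights.

As a matrix, $S$ always denotes the $V\times V$ block. Put $\Delta=1-S$ and $\Theta=\Delta^{-1}$.

Each site carries $n$ orbitals, and $N=nK$. For orbitals $i\in x$ and $j\in y$, let $s_{ij}=S_{xy}/n$. The Wegner orbital Hamiltonian [We] is
$$H=\sum_\alpha\xi_\alpha A_\alpha .$$
The $\xi_\alpha$ are independent copies of $\xi$, and $A_\alpha$ runs over the matrices
$$\sqrt{2s_{ii}/\beta}\,|i\rangle\langle i|,\qquad \sqrt{s_{ij}/\beta}\,\big(|i\rangle\langle j|+|j\rangle\langle i|\big)\quad(i<j).$$
When $\beta=2$ we also include $\mathrm i\sqrt{s_{ij}/2}\,(|i\rangle\langle j|-|j\rangle\langle i|)$ for $i<j$.

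For $a\in\{\mathsf L,\mathsf R\}$, attach to each orbital $i\in x$ an ideal half-line with unit hopping, with coupling $\sqrt{S_{xa}}$. Let $\Gamma_a$ be the diagonal matrix with entries $(\Gamma_a)_{ii}=S_{xa}$, and let $\Gamma=\Gamma_{\mathsf L}+\Gamma_{\mathsf R}$. The boundary Green function of a half-line is
$$m=\tfrac12\big(-E+\mathrm i\sqrt{4-E^2}\big).$$
Thus $|m|=1$ and $m+m^{-1}=-E$. Put $\rho=m-\bar m$, so that $-\rho^2=4-E^2$.

The standard scattering formula [FL] defines
$$G=(H-E-m\Gamma)^{-1},\qquad T=-\rho^2\,\Gamma_{\mathsf L}^{1/2}G\,\Gamma_{\mathsf R}\,G^*\Gamma_{\mathsf L}^{1/2},\qquad g=\operatorname{Tr}T .$$
Set $T=0$ if the inverse does not exist. With $\Omega=(\Gamma_{\mathsf L}^{1/2},\Gamma_{\mathsf R}^{1/2})$, the identity $G-G^*=\rho G^*\Gamma G$ shows that the scattering matrix $1+\rho\,\Omega^*G\Omega$ is unitary. Hence $0\le T\le1$.

### 1.3 Results

Let $u$ be the classical potential, defined by $u_{\mathsf L}=0$, $u_{\mathsf R}=1$ and $\sum_{y\in\bar V}S_{xy}\delta_{xy}=0$, where $\delta_{xy}=u_y-u_x$. Define
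$$e_x=\tfrac12\sum_{y\in\bar V}S_{xy}\delta_{xy}^2,\qquad g_0=n(4-E^2)\sum_xS_{x\mathsf R}(1-u_x),$$
$$\mathcal U=\Theta^{1/2}\operatorname{diag}(e)\,\Theta^{1/2},\qquad \varepsilon^2=\Big(\max_x\Theta_{xx}\Big)\sum_xe_x^2 .$$
Thus $e$ is the density of Joule heat, and $g_0$ is $n(4-E^2)$ times the effective conductance of the network.

**Theorem 1 (networks).** There is an absolute constant $C_0$ such that, for every network, every $n\ge K^{C_0}$ and every $y\in\mathbb R$,
$$\mathbb Eg=g_0-2\beta'\operatorname{Tr}\mathcal U+O\big(\|e\|_1+n^{-1/3}\big),$$
$$\operatorname{Var}g=\frac{12}{\beta}\operatorname{Tr}\mathcal U^2+O\Big(\varepsilon\sqrt{\operatorname{Tr}\mathcal U^2}+\varepsilon^2+n^{-1/3}\Big),$$
$$\mathbb E\exp\big(\mathrm iy(g-\mathbb Eg)\big)=\exp\big(-\tfrac12y^2\operatorname{Var}g\big)+O\big((1+|y|)^5n^{-1/3}\big).$$

Now let $d\le3$ and $V=\prod_{i=1}^d\{1,\dots,L_i\}$, where $L_1=L\to\infty$ and $L_i/L\to a_i\in(0,\infty)$. Fix $0<b<1/(2d)$. Give weight $b$ to nearest-neighbour pairs, to the edges from the face $x_1=1$ to $\mathsf L$, and to the edges from the face $x_1=L$ to $\mathsf R$. Put the remaining weight on $S_{xx}$. Then
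$$g_0=(4-E^2)\,bn\,\frac{L_2\cdots L_d}{L+1}.$$
For $j\ge2$, define
$$\zeta_j=\pi^{-2j}\sum_{k_1\ge1,\ k_2,\dots,k_d\ge0}\Big(\sum_{i=1}^d k_i^2/a_i^2\Big)^{-j}.$$
Finally, define random variables $\Phi_{2p}$ by the formal series
$$\Phi(t)=-\log\det(1-T\sin^2t)=\sum_{p\ge1}\Phi_{2p}t^{2p}.\tag{1}$$
Then $\Phi_2=g$, and $(\Phi_2,\dots,\Phi_{2k})$ is a fixed invertible linear image of $(\operatorname{Tr}T,\dots,\operatorname{Tr}T^k)$.

**Theorem 2 (boxes).** For each $k\ge1$ there is $C_k$ such that the following hold as $L\to\infty$ with $n\ge L^{C_k}$.

1. *Universal fluctuations.* We have $\operatorname{Var}g\to12\zeta_2/\beta$, and $g-\mathbb Eg$ converges in law to $\mathcal N(0,12\zeta_2/\beta)$.

2. *Ohm's law and weak localization.*
$$\mathbb Eg-g_0=\begin{cases}-\beta'/3+o(1),&d=1,\\ -\beta'(a_2/\pi)\log L+o(\log L),&d=2,\\ O(L),&d=3.\end{cases}$$

3. *Bimodal law.* In probability,
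$$\frac{\operatorname{Tr}T^k}{g_0}\to\int_0^1x^k\,\frac{dx}{2x\sqrt{1-x}} .$$

4. *Linear statistics.* The vector $(\Phi_{2p}-\mathbb E\Phi_{2p})_{p\le k}$ converges in law to a centred Gaussian vector with covariance
$$\lim\operatorname{Cov}(\Phi_{2p},\Phi_{2q})=\frac4\beta\binom{2p+2q}{2p}\frac{\zeta_{p+q}}{p+q}.$$

For a wire, $12\zeta_2=2/15$. For a square, $12\zeta_2=2\mathsf C/\pi^2=0.1856\ldots$, where $\mathsf C$ is Catalan's constant. For a cube, $12\zeta_2\approx0.314$. These are the predicted constants. They do not depend on $E$, on $b$, or on the law of $\xi$.

**Scope.** The condition $n\ge L^{C_k}$ covers a polynomial part of the expected metallic regime, which in $d=1$ is $1\ll L\ll n$. We do not reach that whole regime, and we do not treat the one-orbital Anderson model.

### 1.4 Method

We start from the idea of Z. Wang and J. Yao [WY], developed for stochastic block models. For a block-Wigner-type matrix, the cumulant expansion of [KKP] closes into finite linear systems for block traces of products of resolvents. These systems determine the order-one mean and the Gaussian fluctuations. We apply this idea to Nazarov's $2\times2$ representation of (1) [N1, N2].

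Two further steps are needed. First, [WY] works at a fixed distance from the spectrum, whereas our energy is real and lies in the bulk. Section 2 shows that the leads alone make the resolvent bounded. Second, the linear systems become singular as the network grows. Section 4 isolates their singular part and finds that it is universal.

## 2. A priori estimates

We assume throughout that $n$ is large and that $n\ge K^{C_0}$, where $C_0\ge30$ is as large as needed. For bounded $n$, Theorem 1 is trivial. An event is *overwhelming* if its complement has probability $O(n^{-p})$ for every $p$.

The quantity $\Theta_{xx}$ is the effective resistance from $x$ to the terminals, so $1\le\Theta_{xx}\le K/s_0$. The maximum principle gives $0\le\Theta_{xy}\le\Theta_{xx}$. The random walk with weights $S_{xy}$ therefore reaches a terminal in expected time at most $K^2/s_0$. By Markov's inequality and the Markov property,
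$$\|\Theta\|_{\ell^\infty\to\ell^\infty}\le CK^2,\qquad\|S^j\mathbf 1\|_\infty\le2\exp(-cj/K^2).\tag{2}$$

Let $z=rm$ with $0\le r\le1$. The matrix $S-s_0$ has norm at most $1-s_0$ on every $\ell^p$. Since $m^2\ne1$, the continuous function $|1-z^2s_0|-r^2(1-s_0)$ is positive on $[0,1]$. A Neumann series gives
$$\|(1-z^2S)^{-1}\|_{\ell^p\to\ell^p}\le C\qquad(1\le p\le\infty).\tag{3}$$

We identify functions on $V$ with the corresponding diagonal matrices. For $0<r\le1$, put
$$G_r=(H+z^{-1}+zS\mathbf 1)^{-1}=z\,(1+zH+z^2S\mathbf 1)^{-1}.$$
Since $\Gamma=1-S\mathbf 1$, we have $G_1=G$. Taking imaginary parts gives the deterministic bound
$$\|G_r\|\le Cr/(1-r^2).\tag{4}$$

**Lemma 3.** For each $r\in(0,1]$, the event $\|G_r\|\le CK^4$ is overwhelming, uniformly in $r$.

*Proof.* We use the following combination of [BBH, Theorem 2.1] and [BH, Theorem 2.6], in their arXiv numbering. Let $X=X_0+\sum\xi_\alpha X_\alpha$ be Hermitian of dimension $N'$, with independent standardized $\xi_\alpha$ and $\|\xi_\alpha X_\alpha\|\le R$. Let $\sigma^2=\|\sum X_\alpha^2\|$, and let $v^2$ be the norm of the covariance matrix of the entries of $X$. Let $X_{\rm free}$ be obtained by replacing the $\xi_\alpha$ with free standard semicircular variables. Then, with probability at least $1-(N'+1)\exp(-w)$, the spectrum of $X$ lies within distance
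$$C\big(v^{1/2}\sigma^{1/2}(\log N')^{3/4}+vw^{1/2}+R^{1/3}\sigma^{2/3}w^{2/3}+Rw\big)\tag{5}$$
of the spectrum of $X_{\rm free}$.

Truncate the $\xi_\alpha$ at $n^{1/100}$ and restandardize them. Also replace the diagonal $A_\alpha$ by $\sqrt{s_{ii}}\,|i\rangle\langle i|$. This gives $\hat H=\sum\hat\xi_\alpha\hat A_\alpha$, and $\|H-\hat H\|\le n^{-1/3}$ is overwhelming.

Apply (5) to the Hermitian dilation of $1+z\hat H+z^2S\mathbf 1$, with $w=n^{1/100}$. Here $\sigma\le1$, $v\le Cn^{-1/2}$ and $R\le Cn^{-1/2+1/100}$. So (5) is $O(n^{-1/7})=o(K^{-4})$.

It remains to bound the inverse in the free model. Write the semicircular variables as $l_\alpha+l_\alpha^*$, where the creation operators satisfy $l_\alpha^*l_\gamma=1_{\alpha=\gamma}$. Put $\mathfrak l=\sum\hat A_\alpha\otimes l_\alpha$. For every function $f$ on $V$ we have $\mathfrak l^*f\,\mathfrak l=Sf$. This gives a factorization, in the spirit of [Le]:
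$$1+z(\mathfrak l+\mathfrak l^*)+z^2S\mathbf 1=(1+z\mathfrak l^*)(1+z\mathfrak l).$$
It also gives $\|\mathfrak l^j\|^2=\|S^j\mathbf 1\|_\infty$. By (2), each factor has an inverse of norm at most $\sum_j\|\mathfrak l^j\|\le CK^2$. The free dilation therefore has no spectrum in $(-cK^{-4},cK^{-4})$, and the lemma follows. ∎

Write $X\prec\psi$, or $X=O_\prec(\psi)$, if there is $C$ such that
$$(\mathbb E\|X\|^p)^{1/p}\le C_{p,\eta}K^Cn^\eta\psi\quad\text{for all }p\ge1,\ \eta>0 .$$
The exponent $C$ will depend only on the degree at which power series are truncated.

Let $r_*=1-n^{-10}$. For $r\le r_*$, Lemma 3 and (4) give $G_r\prec1$. This remains true with a supremum over all values of one variable $\xi_\alpha$ of modulus at most $|\xi_\alpha|+|\xi_\alpha'|$, where $\xi'_\alpha$ is an independent copy. Indeed, such a change moves $H$ by at most $n^{-1/3}$ with overwhelming probability. We use this for all Taylor remainders.

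For fixed $r\le r_*$, a *word* is a sum of boundedly many products, of bounded length, of $G_r$, $G_r^*$ and deterministic matrices that are $\prec1$. Put $\partial_\alpha=\partial/\partial\xi_\alpha$. The derivative of a word has the form
$$\partial_\alpha X=-\sum X_1A_\alpha X_2,\tag{6}$$
with words $X_1,X_2$ that do not depend on $\alpha$. Each $A_\alpha$ has rank at most two and norm $O(n^{-1/2})$. We write $\|\cdot\|_p$ for Schatten norms.

**Lemma 4.** For a word $X$ and a deterministic matrix $Q$,
$$\operatorname{Tr}QX-\mathbb E\operatorname{Tr}QX\prec n^{-1/2}\|Q\|_2 .$$

*Proof.* Let $F=\operatorname{Tr}QX$, and let $F^{(\alpha)}$ be obtained by resampling $\xi_\alpha$. The moment Efron–Stein inequality [BBLM] bounds the $L^p$ norm of $F-\mathbb EF$, for $p\ge2$, by $C_p$ times that of $(\sum_\alpha|F-F^{(\alpha)}|^2)^{1/2}$.

Expand each difference to second order, using $\max_\alpha|\xi_\alpha-\xi'_\alpha|\prec1$. The first two derivatives are sums of terms $\operatorname{Tr}A_\alpha R$ and $\operatorname{Tr}A_\alpha X'A_\alpha R$. Here $X'$ is a word, $R$ does not depend on $\alpha$, and $\|R\|_2\prec\|Q\|_2$. We have
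$$\sum_\alpha|\operatorname{Tr}A_\alpha R|^2\le\frac Cn\|R\|_2^2,\qquad\sum_\alpha|\operatorname{Tr}A_\alpha X'A_\alpha R|^2\le\frac{CN}{n^2}\|X'\|^2\|R\|_2^2 .$$
Each of the at most $N^2$ remainders is $\prec n^{-3/2}\|Q\|_2$. Summing the squares proves the claim. ∎

We use the cumulant expansion [KKP] in the form
$$\mathbb E\,\xi\psi(\xi)=\sum_{k=1}^p\frac{\kappa_{k+1}}{k!}\mathbb E\psi^{(k)}(\xi)+O\Big(\mathbb E(1+|\xi|)^{p+2}\sup_{|y|\le|\xi|}|\psi^{(p+1)}(y)|\Big).\tag{7}$$
It is exact for polynomials of degree at most $p$, and the remainder follows from Taylor's theorem. Direct computation also gives
$$\sum_\alpha(A_\alpha XA_\alpha)_{ij}=1_{i=j}\sum_ls_{il}X_{ll}+\beta's_{ij}X_{ji},\tag{8}$$
$$\sum_\alpha\operatorname{Tr}(A_\alpha X)\operatorname{Tr}(A_\alpha X')=\sum_{i,j}s_{ij}X_{ij}(X'_{ji}+\beta'X'_{ij}).\tag{9}$$

In the notation of (6), it follows that
$$\mathbb E(HX)_{ii}=-\sum\mathbb E\Big[\sum_ls_{il}(X_1)_{ll}\,(X_2)_{ii}\Big]+O_\prec(n^{-1/2}).\tag{10}$$
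To see this, apply (7) with $p=1$. Only $O(N)$ indices $\alpha$ meet row $i$, and each remainder is $\prec n^{-3/2}$. The $\beta'$ term from (8) is $\prec n^{-1}$ by Cauchy–Schwarz.

## 3. A central limit theorem for the generating function

From now on, functions of $t,t_1,t_2$ are formal power series, truncated at a fixed degree in each variable. Estimates are coefficientwise. Logarithms of determinants are normalized to vanish at the origin.

### 3.1 The doubled resolvent

Let
$$J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad O_\theta=\exp(\theta J),\qquad\Lambda_0=\operatorname{diag}(m,\bar m).$$
Put $M_{\mathsf L}=\Lambda_0$, $M_{\mathsf R}=O_t\Lambda_0O_{-t}$ and
$$Z_x(t)=E+S_{x\mathsf L}M_{\mathsf L}+S_{x\mathsf R}M_{\mathsf R}.$$
We regard $H$ and $Z$ as operators on $\mathbb C^N\otimes\mathbb C^2$. Whenever $G$ exists,
$$\Phi(t)=-\log\det(H-Z(t)).\tag{11}$$
Indeed, in the basis $(\cos t,\sin t)$, $(0,1)$ of $\mathbb C^2$, the operator $H-Z(t)$ is
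$$\begin{pmatrix}G^{-1}&-\rho\,\Gamma_{\mathsf R}\sin t\\ \rho\,\Gamma_{\mathsf L}\sin t&(G^*)^{-1}\end{pmatrix},$$
and (11) follows by taking a Schur complement.

We regularize by setting
$$\mathbf G(t)=\Big(G_{r_*}^{-1}\oplus(G_{r_*}^*)^{-1}-Z(t)+Z(0)\Big)^{-1},\qquad\tilde\Phi=\log\det\mathbf G .$$
The four $N\times N$ blocks of each coefficient of $\mathbf G$ are words, and $(H-Z)\mathbf G=1+O_\prec(n^{-10})$. Since $J\mathbf G^*J^{-1}=\mathbf G$, the coefficients of $\tilde\Phi$ are real.

Lemma 3 and the resolvent identity give $\tilde\Phi-\Phi\prec n^{-9}$. On the exceptional event we use $0\le T\le1$ and (4). It therefore suffices to study $\tilde\Phi$, which satisfies
$$\tilde\Phi'=\operatorname{Tr}\mathbf GZ',\qquad\partial_\alpha\tilde\Phi(t)=-\operatorname{Tr}A_\alpha\big(\mathbf G(t)-\mathbf G(0)\big).\tag{12}$$

Let $M_x(t)$ be the $2\times2$ solution of the Dyson equation
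$$-M_x^{-1}=Z_x+(SM)_x=E+\sum_{y\in\bar V}S_{xy}M_y,\qquad M_x(0)=\Lambda_0 .\tag{13}$$
Its linearization is $\mathcal LX=M^{-1}XM^{-1}-SX$. At $t=0$ this acts on the four matrix entries as $\bar m^2-S$, $\Delta$, $\Delta$ and $m^2-S$. By (2) and (3), equation (13) has a unique formal solution, and $M\prec1$. Uniqueness gives $M_x^{\mathsf T}=M_x$.

Write $\operatorname{tr}$ for the unnormalized trace on $\mathbb C^2$, and put $\langle X,X'\rangle=\sum_x\operatorname{tr}X_xX'_x$. The operator $\mathcal L$ is symmetric for this bilinear form, and $\mathcal LM'=Z'$. Define
$$\mathbf M_x=M_x(t_1)\otimes M_x(t_2),\qquad\mathcal C(t_1,t_2)=-\log\det(1-\mathbf MS),\qquad\tau_{xy}=\operatorname{tr}M_xM_y .$$
Define $\mu_0$ by $\mu_0'=\langle M,Z'\rangle$ and $\mu_0(0)=0$. Finally, put
$$\mu_1(t)=\beta'\Big(\tfrac12\mathcal C(t,t)+\log\det\big(1-(\det M)S\big)\Big)+\frac{\kappa_4}{4\beta}\sum_{x,y\in V}S_{xy}^2\operatorname{tr}\big[(M_xM_y)^2\big],$$
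$$\mathcal V(t_1,t_2)=\frac2\beta\,\mathcal C(t_1,t_2)+\frac{\kappa_4}{2\beta}\sum_{x,y\in V}S_{xy}^2\,\tau_{xy}(t_1)\tau_{xy}(t_2).$$
Here $\det M$ is the function $x\mapsto\det M_x$.

**Proposition 5.** Let $\lambda$ extract a fixed real linear combination of nonconstant coefficients, and let $F=\lambda\tilde\Phi$. Then
$$\mathbb EF=\lambda(n\mu_0+\mu_1)+O_\prec(n^{-1/2}),\qquad\operatorname{Var}F=(\lambda\otimes\lambda)\mathcal V+O_\prec(n^{-1/2}),$$
$$\mathbb E\exp\big(\mathrm iy(F-\mathbb EF)\big)=\exp\big(-\tfrac12y^2\operatorname{Var}F\big)+O_\prec\big((1+|y|)^5n^{-1/2}\big).$$

The rest of this section proves the proposition.

### 3.2 The cumulant expansion

Let $\mathbf G_{ij}$ denote the $2\times2$ entries of $\mathbf G$, and put
$$Y_x=\frac1n\sum_{i\in x}\mathbf G_{ii},\qquad W_x=\frac1n\sum_{i\in x}(H\mathbf G)_{ii}+(SY)_xY_x .$$
For a deterministic family $B=(B_x)\prec1$ of $2\times2$ matrices, let $\varphi_\alpha=\operatorname{Tr}A_\alpha\mathbf GB$. By (8),
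$$n\langle W,B\rangle=\sum_\alpha(\xi_\alpha\varphi_\alpha-\partial_\alpha\varphi_\alpha)-\beta'\mathcal Q,\qquad\mathcal Q=\sum_{i,j}s_{ij}\operatorname{tr}(\mathbf G_{ij}\mathbf G_{ij}B_j),\tag{14}$$
where $B_j=B_y$ for $j\in y$. Note that $\mathcal Q\prec1$.

Let $f$ be a function for which $|f(\mathbb EF)|$ and the sup norms of $f',\dots,f^{(4)}$ are bounded. The errors below are linear in this bound. Lemma 4 gives $f(F)\prec1$.

**Lemma 6.** Up to an error $O_\prec(n^{-1/2})$,
$$\sum_\alpha\mathbb E\big[(\xi_\alpha\varphi_\alpha-\partial_\alpha\varphi_\alpha)f(F)\big]=\sum_\alpha\mathbb E\Big[\varphi_\alpha\,\partial_\alpha F\,f'(F)+\frac{\kappa_4}6\partial_\alpha^3\varphi_\alpha\,f(F)+\frac{\kappa_4}2\partial_\alpha\varphi_\alpha\,\partial_\alpha^2F\,f'(F)\Big].$$
In the $\kappa_4$ terms one may keep only the off-diagonal $A_\alpha$, and only products of diagonal entries $\mathbf G_{ii}$.

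*Proof.* Apply (7) with $p=3$ to $\varphi_\alpha f(F)$. The remainders sum to $O_\prec(N^2n^{-5/2})$. The diagonal $A_\alpha$ contribute $O_\prec(Nn^{-3/2})$ to the $\kappa_3$ and $\kappa_4$ terms.

Now let $A_\alpha$ be supported on $\{i,j\}$ with $i<j$. We may fix the sites of $i$ and $j$, and whether $A_\alpha$ is real or imaginary, at the cost of a factor $2K^2$.

Each $\kappa_3$ term contains three factors $A_\alpha$, distributed among traces. One of these traces contains an odd number of them. When it is written out in entries, every resulting product contains an off-diagonal entry.

Products with at least two off-diagonal entries are controlled by $\sum_{i,j}|X_{ij}X'_{ij}|\prec n$, valid for words $X,X'$ and their transposes. Products with exactly one sum to $\sum_{i<j}a_iX_{ij}b_j$, where $\max|a_i|+\max|b_j|\prec1$. This is also $\prec n$, because triangular truncation increases the operator norm by at most a factor $C\log N$. The $\kappa_3$ terms carry a factor $n^{-3/2}$, so they are negligible.

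The $\kappa_4$ terms carry a factor $n^{-2}$. Since $\sum_{i,j}|X_{ij}|\prec n^{3/2}$, products containing an off-diagonal entry are negligible. Only terms in which every trace contains an even number of factors $A_\alpha$ survive. In $\partial_\alpha^3(\varphi_\alpha f(F))$ these are $\partial_\alpha^3\varphi_\alpha\, f$ and $3\,\partial_\alpha\varphi_\alpha\,\partial_\alpha^2F\,f'$. ∎

### 3.3 Closing the block equations

Define
$$\Pi_{xy}=\frac1n\sum_{i\in x,\ j\in y}\mathbf G_{ij}(t_1)\otimes\mathbf G_{ji}(t_2)^{\mathsf T}.$$

**Lemma 7.** For $i\in x$,
$$Y_x-M_x\prec n^{-1},\qquad\mathbf G_{ii}-M_x\prec n^{-1/2},\qquad\Pi-(1-\mathbf MS)^{-1}\mathbf M\prec n^{-1/2}.$$

*Proof.* Equation (14) and Lemma 6 with $f=1$ give $\mathbb EW\prec n^{-1}$. Also $W=1+(Z+SY)Y+O_\prec(n^{-10})$, and $Y-\mathbb EY\prec n^{-1}$ by Lemma 4. Hence $W\prec n^{-1}$.

The same argument applies with $G_r$ in place of $\mathbf G$, for any $r\le r_*$. Call the resulting scalar quantity $W^r$, and let $d_x=n^{-1}\sum_{i\in x}(G_r)_{ii}-z$. The equation defining $G_r$ gives
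$$(1-z^2S)d=z(Sd)d-zW^r .$$
Take expectations and use (3) and Lemma 4. For $C_0$ large,
$$\|\mathbb Ed\|_\infty\le C\|\mathbb Ed\|_\infty^2+O_\prec(n^{-1}),$$
where the last term is uniformly small. The function $r\mapsto\mathbb Ed$ is continuous and tends to $0$ as $r\to0$, by (4). By continuity, $\mathbb Ed\prec n^{-1}$ up to $r=r_*$. Together with Lemma 4, this proves the first claim in degree zero.

By (13), for $i\in x$,
$$\mathbf G_{ij}=1_{i=j}M_x-M_x(H\mathbf G)_{ij}-M_x(SM)_x\mathbf G_{ij}+O_\prec(n^{-10}).\tag{15}$$
Put $D=Y-M$. Averaging the diagonal entries in (15) gives
$$\mathcal LD=\big((SD)D-W\big)M^{-1}+O_\prec(n^{-10}).\tag{16}$$
Let $D_k$ be the coefficient of $t^k$ in $D$; a priori $D_k\prec1$. For $k\ge1$, equation (16) expresses $\mathcal L(0)D_k$, up to $O_\prec(n^{-10})$, through terms that each contain a coefficient of $W$ or some $D_j$ with $j<k$. Induction gives $D\prec n^{-1}$.

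Next, (10) gives $\mathbb E(H\mathbf G)_{ii}=-(SM)_x\mathbb E\mathbf G_{ii}+O_\prec(n^{-1/2})$. With (15) and Lemma 4, this proves the second claim.

Finally, apply (10) componentwise to the product of $\mathbf G(t_1)$, the projection onto site $y$, and $\mathbf G(t_2)$. Differentiating the two resolvents produces two terms:
$$\frac1n\sum_{i\in x,\,j\in y}\mathbb E\,(H\mathbf G(t_1))_{ij}\otimes\mathbf G_{ji}(t_2)^{\mathsf T}=-\big((SM)_x(t_1)\otimes1\big)\mathbb E\Pi_{xy}-\big(1\otimes M_x(t_2)\big)(S\,\mathbb E\Pi)_{xy}+O_\prec(n^{-1/2}).$$
Inserting (15) in the definition of $\Pi$ now gives
$$\mathbb E\Pi=\mathbf M+\mathbf MS\,\mathbb E\Pi+O_\prec(n^{-1/2}).$$
By (2) and (3), $(1-\mathbf MS)^{-1}\prec1$. Lemma 4 completes the proof. ∎

### 3.4 Proof of Proposition 5

Choose $B=M^{-1}M'$. By (12), (16) and the symmetry of $\mathcal L$,
$$\tilde\Phi'-n\mu_0'=n\langle D,\mathcal LM'\rangle=-n\langle W,B\rangle+O_\prec(n^{-1}).\tag{17}$$
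We multiply by $f(F)$ and apply (14) and Lemma 6. Each resulting term is evaluated by Lemma 7. Below, $\approx$ means equality up to $O_\prec(n^{-1/2})$, and $\lambda$ acts on the variable $t_2$.

*The second-cumulant term.* When $\beta=1$ we have $\mathbf G_{ij}=\mathbf G_{ji}^{\mathsf T}$. So (9) and (12) give, for both values of $\beta$,
$$-\sum_\alpha\varphi_\alpha\partial_\alpha F=\frac2\beta\,\lambda\operatorname{Tr}\big[\Pi(t,t_2)(B\otimes1)S\big]\approx\frac2\beta\,\lambda\,\partial_t\mathcal C(t,t_2).$$

*The term $\mathcal Q$.* It is present only for $\beta=1$. Let $\mathfrak F$ be the flip on $\mathbb C^2\otimes\mathbb C^2$. It commutes with $\mathbf M(t,t)$, so
$$\mathcal Q=\operatorname{Tr}\big[\mathfrak F\,\Pi(t,t)(1\otimes B)S\big]\approx\tfrac12\operatorname{Tr}\Big[\mathfrak F(1-\mathbf MS)^{-1}\frac{d\mathbf M(t,t)}{dt}S\Big].$$
The flip is the identity minus twice the projection onto the antisymmetric line. On that line, $M_x\otimes M_x$ acts as $\det M_x$. Therefore
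$$\mathcal Q\approx\frac d{dt}\Big(\tfrac12\mathcal C(t,t)+\log\det\big(1-(\det M)S\big)\Big).$$

*The fourth-cumulant terms.* Suppose $A_\alpha$ joins the sites $x,y$, and put $a^2=S_{xy}/(\beta n)$. Keeping only diagonal entries and replacing them by $M$ turns $\partial_\alpha\varphi_\alpha$, $\partial_\alpha^2F$ and $\partial_\alpha^3\varphi_\alpha$ into
$$-a^2\tau_{xy}',\qquad2a^2\lambda\tau_{xy},\qquad-3a^4\,\partial_t\operatorname{tr}\big[(M_xM_y)^2\big],$$
respectively. Summing $a^4$ over $\alpha$ amounts to summing $S_{xy}^2/(2\beta)$ over ordered pairs $(x,y)$, up to $O_\prec(n^{-1})$. This produces the $\kappa_4$ terms of $\mu_1$ and $\mathcal V$.

Integrate (17) in $t$ and apply $\lambda$. We obtain
$$\mathbb E\big[(F-\lambda(n\mu_0+\mu_1))f(F)\big]=(\lambda\otimes\lambda)\mathcal V\;\mathbb Ef'(F)+O_\prec(n^{-1/2}).$$
The choices $f=1$ and $f(x)=x-\mathbb EF$ give the mean and the variance. Now take $f(x)=\exp(\mathrm iy(x-\mathbb EF))$. The characteristic function $\chi$ of $F-\mathbb EF$ then satisfies
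$$\chi'(y)=-y\operatorname{Var}(F)\chi(y)+O_\prec\big((1+|y|)^4n^{-1/2}\big).$$
Integrating from $\chi(0)=1$ finishes the proof. ∎

## 4. Evaluation of the mean and covariance

This section is deterministic. All constants are now uniform in $K$.

### 4.1 Local frames

The symmetric matrix $M_x(t)$ has distinct eigenvalues at $t=0$. So it has a unique representation
$$M_x=O_{\theta_x}\Lambda_xO_{-\theta_x},\qquad\Lambda_x=\operatorname{diag}(m_x^+,m_x^-),\qquad\theta_x(0)=0 .$$
At the terminals, $\theta_{\mathsf L}=0$, $\theta_{\mathsf R}=t$ and $\Lambda=\Lambda_0$. Put $\rho_x=m_x^+-m_x^-$. Conjugating (13) by $O_{\theta_x}$ gives
$$\sum_{y\in\bar V}S_{xy}\,\rho_y\sin2(\theta_y-\theta_x)=0,\tag{18}$$
$$-1/m_x^\pm=E+\sum_{y\in\bar V}S_{xy}\big(m_y^\pm\mp\rho_y\sin^2(\theta_y-\theta_x)\big).\tag{19}$$

Define
$$h^+=h=2(1-m^2)(1-m^2S)^{-1}e,\qquad h^-=\bar h .$$
By (3), $\|h\|_p\le C\|e\|_p$ for all $p$. Substitution in (18) and (19) shows that, modulo $t^3$,
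$$\theta_x=tu_x,\qquad m_x^\pm=m^{\pm1}(1+t^2h_x^\pm).$$
In particular, the following holds **on every network when we truncate at degree two**. For $S_{xy}>0$,
$$\theta_y-\theta_x=t\delta_{xy}+O(e_x^{3/2}),\qquad m_x^\pm=m^{\pm1}(1+t^2h_x^\pm)+O(e_x^2).\tag{20}$$
Section 5 proves (20) for boxes in every fixed degree. For the rest of this section we assume (20).

We have
$$\tau_{xy}=m_x^+m_y^++m_x^-m_y^--\rho_x\rho_y\sin^2(\theta_y-\theta_x),$$
$$\operatorname{tr}[(M_xM_y)^2]=\tau_{xy}^2-2\det M_x\det M_y .$$
For $S_{xy}>0$ we also have $\delta_{xy}^2\le2e_x/s_0$. The nonconstant coefficients of both traces are therefore $O(e_x+e_y+|h_x|+|h_y|)$. Consequently,
$$\text{the }\kappa_4\text{ terms contribute }O(\|e\|_1)\text{ to means and }O(\varepsilon^2)\text{ to covariances.}\tag{21}$$
Differentiating the formula for $\tau_{x\mathsf R}$ in $\theta_{\mathsf R}$ gives
$$\mu_0'=-\sum_xS_{x\mathsf R}\,\rho\rho_x\sin2(t-\theta_x).\tag{22}$$
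In particular, the coefficient of $t^2$ in $n\mu_0$ is $g_0$.

### 4.2 Three small operators

Let $S^{(p)}$ be the $V\times V$ matrix with entries $S_{xy}\delta_{xy}^p$, and let $q=\operatorname{diag}(\sqrt e)$. Then
$$\|q\|_4^2\le\varepsilon,\qquad\|\Theta^{1/2}q^2\|_2\le\varepsilon .$$

**Lemma 8.** We have $\|S^{(1)}\Theta^{1/2}\|_4^2\le C\varepsilon$. Moreover, each of the operators
$$\Theta^{1/2}S^{(1)}(m^{\pm2}-S)^{-1}S^{(1)}\Theta^{1/2},\qquad\Theta^{1/2}(S^{(2)}-2e)\Theta^{1/2},\qquad\Theta^{1/2}(h^\pm-2e)\Theta^{1/2}$$
has Hilbert–Schmidt norm $O(\varepsilon)$ and trace $O(\|e\|_1)$.

*Proof.* Extend functions on $V$ by zero at the terminals. For $x\in V$ and $y\in\bar V$ with $S_{xy}>0$, put $(\nabla f)_{xy}=\sqrt{S_{xy}}(f_y-f_x)$. Then $\nabla^*\nabla\le2\Delta$, so $\|\nabla\Theta^{1/2}\|\le\sqrt2$.

Harmonicity of $u$ and the definition of $e$ give
$$(S^{(1)}f)_x=\sum_{y\in\bar V}S_{xy}\delta_{xy}(f_y-f_x),\qquad((S^{(2)}-2e)f)_x=\sum_{y\in\bar V}S_{xy}\delta_{xy}^2(f_y-f_x).$$
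By Cauchy–Schwarz,
$$S^{(1)}\Theta^{1/2}=qR_1,\qquad(S^{(2)}-2e)\Theta^{1/2}=q^2R_2,\qquad\|R_1\|+\|R_2\|\le C .$$
The matrix $S^{(1)}$ is antisymmetric, and $\|q\|_2^2=\|e\|_1$. Hölder's inequality and (3) now give the Schatten-4 bound, both bounds for the first operator, and the Hilbert–Schmidt bound for the second.

The trace of the second operator is $\sum_{x,y}S_{xy}\delta_{xy}^2(\Theta_{yx}-\Theta_{xx})$. For fixed $x$, the numbers $S_{xy}(\Theta_{xx}-\Theta_{yx})$ are nonnegative and sum to one over $y\in\bar V$. So this trace is $O(\|e\|_1)$.

For the third operator, write $h-2e=\Delta w$, where $w=-2m^2(1-m^2S)^{-1}e$. By (3), $\|w\|_p\le C\|e\|_p$. Let $[w]$ denote multiplication by $w_x$, either on sites $x$ or on edges $(x,y)$. The discrete product rule reads
$$\operatorname{diag}(\Delta w)=[w]\Delta+\Delta[w]-\nabla^*[w]\nabla .$$
Conjugate by $\Theta^{1/2}$. Each of the first two terms then has trace $\sum_xw_x$ and Hilbert–Schmidt norm at most $C\|\Theta^{1/2}[w]\|_2\le C\varepsilon$. The last term has Schatten $p$-norm at most $C\|w\|_p$, because each site has at most $1/s_0$ neighbours. The case $h^-$ follows by complex conjugation. ∎

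### 4.3 Reduction to the diffusive sector

Conjugate $\mathbf M^{-1}-S$ by the rotations $O_{\theta_x(t_1)}\otimes O_{\theta_x(t_2)}$. The result is
$$\mathcal D_{xy}=1_{x=y}\big(\Lambda_x(t_1)\otimes\Lambda_x(t_2)\big)^{-1}-S_{xy}\,O_{(\theta_y-\theta_x)(t_1)}\otimes O_{(\theta_y-\theta_x)(t_2)},$$
and $\mathcal C=-\log\det\mathbf M-\log\det\mathcal D$.

Label the standard basis of $\mathbb C^2$ by $\pm$. Split $\mathbb C^2\otimes\mathbb C^2$ into the *slow* sector $\mathsf s$, spanned by $+-$ and $-+$, and the *fast* sector $\mathsf f$, spanned by $++$ and $--$. The matrix
$$\mathbb J=t_1J\otimes1+t_2\,1\otimes J$$
exchanges the two sectors.

Put $\hat h=\operatorname{diag}(h^+,h^-)$. By (20), $\mathcal D=\mathcal D_0+\dots+\mathcal D_4$, where
$$\mathcal D_0=(\Lambda_0\otimes\Lambda_0)^{-1}-S,\qquad\mathcal D_1=-S^{(1)}\mathbb J,$$
$$\mathcal D_2=-(\Lambda_0\otimes\Lambda_0)^{-1}\big(t_1^2\,\hat h\otimes1+t_2^2\,1\otimes\hat h\big)-\tfrac12S^{(2)}\mathbb J^2 .$$
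The two remainders have no constant term and are of the following form.

* $\mathcal D_3$ exchanges the sectors. Its entries are $O(S_{xy}\min(e_x,e_y)^{3/2})$.
* $\mathcal D_4$ preserves the sectors. Its entries are $O(S_{xy}e_x^2+1_{x=y}|h_x|^2)$.

All coefficients of all the $\mathcal D_j$ have bounded operator norm.

Summing the absolute values of the entries of $\mathcal D_4$ gives
$$\|\mathcal D_4\|_1+\|\Theta^{1/2}\mathcal D_4\Theta^{1/2}\|_1\le C\varepsilon^2 .$$
It follows that $\|\mathcal D_2\|_2+\|\mathcal D_4\|_2\le C\varepsilon$. By the Schur test, $\mathcal D_3=q^2Rq=qR'q^2$ with $R,R'$ bounded. Hence $\Theta^{1/2}\mathcal D_3$ and $\mathcal D_3\Theta^{1/2}$ have Schatten-$\frac43$ norm $O(\varepsilon^{3/2})$ and Hilbert–Schmidt norm $O(\varepsilon)$.

On the fast sector, $\mathcal D_0$ equals $m^{\mp2}-S$. By (3) it has a bounded inverse there, which we call $\mathcal R$. Therefore
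$$\|\mathcal D_{\mathsf{ff}}^{-1}-\mathcal R\|_2\le C\varepsilon,\qquad\log\det\mathcal D_{\mathsf{ff}}=\operatorname{Tr}\big(\mathcal R(\mathcal D_2)_{\mathsf{ff}}\big)+O(\varepsilon^2).\tag{23}$$

On the slow sector, $\mathcal D_0=\Delta$. Write the normalized Schur complement as
$$\Theta^{1/2}\big(\mathcal D_{\mathsf{ss}}-\mathcal D_{\mathsf{sf}}\mathcal D_{\mathsf{ff}}^{-1}\mathcal D_{\mathsf{fs}}\big)\Theta^{1/2}=1-P-\tilde P,$$
where
$$P=-\Theta^{1/2}(\mathcal D_2-\mathcal D_1\mathcal R\mathcal D_1)_{\mathsf{ss}}\Theta^{1/2}$$
is homogeneous of degree two. The remainder $\tilde P$ is obtained by placing $\Theta^{1/2}$ on both sides of the slow block of
$$-\mathcal D_4+\mathcal D_1(\mathcal D_{\mathsf{ff}}^{-1}-\mathcal R)\mathcal D_1+\mathcal D_1\mathcal D_{\mathsf{ff}}^{-1}\mathcal D_3+\mathcal D_3\mathcal D_{\mathsf{ff}}^{-1}\mathcal D_1+\mathcal D_3\mathcal D_{\mathsf{ff}}^{-1}\mathcal D_3 .$$
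Apply Hölder's inequality to the last four terms, with exponents $(4,2,4)$, $(4,\frac43)$, $(\frac43,4)$ and $(2,2)$. This gives
$$\|\tilde P\|_1\le C\varepsilon^2.\tag{24}$$

Lemma 8 allows us to drop $\mathcal D_1\mathcal R\mathcal D_1$ from $P$, and to replace $h^\pm$ and $S^{(2)}$ by $2e$. Thus
$$\|P-\mathcal U\otimes Q\|_2\le C\varepsilon,\qquad|\operatorname{Tr}(P-\mathcal U\otimes Q)|\le C\|e\|_1,\tag{25}$$
where
$$Q=(2t_1^2+2t_2^2+\mathbb J^2)\big|_{\mathsf s}=t_1^2+t_2^2+2t_1t_2\,(J\otimes J)\big|_{\mathsf s}.$$
The eigenvalues of $Q$ are $(t_1+t_2)^2$ and $(t_1-t_2)^2$. In particular, the energy $E$ has dropped out. Altogether,
$$\mathcal C=-\log\det\mathbf M-\log\det\mathcal D_{\mathsf{ff}}+\sum_{j\ge1}\frac1j\operatorname{Tr}(P+\tilde P)^j.\tag{26}$$
The first term is a function of $t_1$ plus a function of $t_2$, so it does not affect covariances.

### 4.4 Proof of Theorem 1

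Truncate at degree two in each variable. The errors in (20) then vanish, so $\tilde P$ has total degree four.

*Variance.* The coefficient of $t_1^2t_2^2$ in $\frac12\big((t_1+t_2)^4+(t_1-t_2)^4\big)$ is $6$. By (23)–(26),
$$[t_1^2t_2^2]\,\mathcal C=\tfrac12[t_1^2t_2^2]\operatorname{Tr}P^2+O(\varepsilon^2)=6\operatorname{Tr}\mathcal U^2+O\big(\varepsilon\|\mathcal U\|_2+\varepsilon^2\big).$$

*Mean.* In total degree two, the first two terms of (26) are $O(\|e\|_1)$, because $\|h\|_1+\|\mathcal D_2\|_1\le C\|e\|_1$. Hence (25) gives
$$[t^2]\,\mathcal C(t,t)=4\operatorname{Tr}\mathcal U+O(\|e\|_1).$$
Also $\det M_x=1+t^2(h_x^++h_x^-)$ and $S\Theta=\Theta-1$. By Lemma 8,
$$[t^2]\log\det\big(1-(\det M)S\big)=-4\operatorname{Tr}\mathcal U+O(\|e\|_1).$$
With (21), we obtain $[t^2]\mu_1=-2\beta'\operatorname{Tr}\mathcal U+O(\|e\|_1)$.

Now apply Proposition 5 with $\lambda=[t^2]$, together with (21) and (22). For $C_0$ large, every deterministic error $O_\prec(n^{-1/2})$ is $O(n^{-1/3})$. This proves all three statements. ∎

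## 5. Boxes: proof of Theorem 2

Put $\ell=1/(L+1)$. Then $u_x=\ell x_1$ and $e_x=b\ell^2$, so $\mathcal U=b\ell^2\Theta$.

**The spectrum of $\mathcal U$.** The operator $\Delta/b$ is the lattice Laplacian, with Dirichlet conditions in direction $1$ and Neumann conditions in the other directions. So $\mathcal U$ has eigenvalues $\ell^2/\nu_{\mathbf k}$, where
$$\nu_{\mathbf k}=4\sin^2\frac{\pi k_1\ell}2+\sum_{i\ge2}4\sin^2\frac{\pi k_i}{2L_i},\qquad1\le k_1\le L,\quad0\le k_i<L_i .$$
We have $\nu_{\mathbf k}/\ell^2\ge c|\mathbf k|^2$, and $\nu_{\mathbf k}/\ell^2\to\pi^2\sum k_i^2/a_i^2$ for fixed $\mathbf k$. Since $d\le3$, dominated convergence gives
$$\operatorname{Tr}\mathcal U^j\to\zeta_j\qquad(j\ge2).$$

Similarly, $\operatorname{Tr}\mathcal U\to1/6$ for $d=1$, and $\operatorname{Tr}\mathcal U=O(L)$ for $d=3$. For $d=2$, use
$$\nu_{\mathbf k}^{-1}=\pi^{-2}\big(k_1^2\ell^2+k_2^2/L_2^2\big)^{-1}+O(1)$$
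and compare the sum with an integral. This gives
$$\operatorname{Tr}\mathcal U=\frac{\ell L_2}{2\pi}\log L+O(1).$$

The normalized eigenfunctions are bounded by $CK^{-1/2}$, so $\max_x\Theta_{xx}\le CK^{-1}\operatorname{Tr}\Theta$. Therefore
$$\varepsilon^2\le C\ell^2\operatorname{Tr}\mathcal U\to0,\qquad\|e\|_1=O(L^{d-2}).$$
Parts 1 and 2 now follow from Theorem 1.

**Proof of (20) in every degree.** The matrix $S$ preserves functions of $x_1$. By the recursive construction of $M$, the solution therefore depends only on $j=x_1$. Label the terminals $0$ and $L+1$, and put $\omega_j=\theta_{j+1}-\theta_j$ for $0\le j\le L$. Then $\sum_j\omega_j=t$, and (18) says that
$$\rho_j\rho_{j+1}\sin2\omega_j\quad\text{is independent of }j.\tag{27}$$

We must show that, in each degree $p\ge3$, the coefficient of $\omega_j$ is $O(\ell^3)$ and that of $m_j^\pm$ is $O(\ell^4)$. Suppose that (20) holds in degrees below $p$. In those degrees, the coefficients of $\omega_j$ are $O(\ell)$, and the nonconstant coefficients of $m_j^\pm$ are $O(\ell^2)$.

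The coefficient of $t^p$ in (27) is then $2\rho^2[t^p]\omega_j+O(\ell^3)$. Since $\sum_j[t^p]\omega_j=0$, we obtain $[t^p]\omega_j=O(\ell^3)$.

In the coefficient of $t^p$ in (19), the sine terms and all nonlinear terms of $1/m_x^\pm$ are $O(\ell^4)$. Thus
$$(m^{\mp2}-S)\,[t^p]m^\pm=O(\ell^4).$$
The bound (3) on $\ell^\infty$ completes the induction.

**Part 4.** The norm $\|\mathcal U\|_2$ is bounded and $\varepsilon\to0$. Let $p,q\ge1$ and $j=p+q$. By (23)–(26),
$$[t_1^{2p}t_2^{2q}]\,\mathcal C=\frac{\operatorname{Tr}\mathcal U^j}{j}\,[t_1^{2p}t_2^{2q}]\Big((t_1+t_2)^{2j}+(t_1-t_2)^{2j}\Big)+O(\varepsilon).$$
This tends to $\frac2j\binom{2j}{2p}\zeta_j$. By (21), the $\kappa_4$ term tends to zero. Proposition 5, polarization and the Cramér–Wold device prove part 4.

**Part 3.** By (20) and (22), $n\mu_0=g_0\,(t^2+O(\ell^2))$ coefficientwise. The coefficients of $\mu_1$ are $O(K^C)$, and those of $\Phi$ have bounded variance. Since $g_0\ge cn/L$, for $C_k$ large we have $\Phi(t)/g_0\to t^2$ in probability, up to degree $2k$.

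Put $s=\sin t$ and compare coefficients in the two expansions
$$\Phi=\sum_{p\ge1}\frac{s^{2p}}p\operatorname{Tr}T^p,\qquad\arcsin^2s=\sum_{p\ge1}\frac{s^{2p}}p\int_0^1x^p\frac{dx}{2x\sqrt{1-x}} .$$
This proves part 3 and completes the proof of Theorem 2. ∎
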